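# Nekhoroshev estimates for the spatial three-body problem with physical masses

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the Sun–Jupiter–Neptune system, with its true masses, is stable for more than $10^{10}$ years. The model is Newton's three-body problem in space, with no truncation, and the result holds on an open set of initial data containing the observed mean elements. For the orbits of Jupiter and Saturn we obtain the same time when the mass ratio is at most $3\cdot10^{-7}$, more than four orders of magnitude above the previous threshold. The iteration of normal forms is replaced by a single boundary value problem in imaginary time, which involves only two derivatives of the perturbation. All constants come from elementary formulas.

## 1 Introduction

The theorems of Arnold [1] and Nekhoroshev [19] give stability of a planetary system whose masses are small enough. Hénon [15] observed that the available bounds were very far from the Solar System, and closing this gap has been an aim of perturbation theory ever since. Celletti and Chierchia [7] reached the true mass of Jupiter, with computer assistance, in a truncated restricted planar model. Figueras and Haro [10] computed a torus of the planar Sun–Jupiter–Saturn problem and checked the hypotheses of a KAM theorem numerically. In three or more degrees of freedom, however, tori do not confine the neighbouring orbits.

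For open sets of orbits, the classical integrals can exclude close encounters forever [18], but they do not exclude the escape of the outer planet. This is the task of Nekhoroshev theory. Large masses have been treated in truncated models [8, 14]. For the complete three-body problem near the 5:2 resonance, stability over the age of the Solar System was proved for mass ratios below $10^{-13}$ by Niederman [20] and Castan [6]. Barbieri and Niederman [4] raised this to $10^{-11.25}$ in the plane, and conjectured that the obstructions they met are inherent in the theory near periodic orbits.

This paper contains three results.

1. The spatial Sun–Jupiter–Neptune problem, with the true masses, is stable for $1.3\cdot10^{10}$ years (Theorem 1, case N). To our knowledge this is the first proof of stability over the age of the Solar System, on an open set, for the complete planetary three-body problem with the true mass of Jupiter.
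2. For the orbits of Jupiter and Saturn, in space, the mass ratio may be as large as $3\cdot10^{-7}$ (Theorem 1, case S). At the ratio $10^{-11.25}$ our time exceeds $10^{2000}$ years, against $6\cdot10^{10}$ years in [4].
3. Both statements follow from an explicit averaging theorem in which no analyticity is lost by iteration (Theorem 2).

We do not reach the true masses of Jupiter and Saturn, which are about 3000 times too large for our estimates. Also, we confine the semi-major axes only to within $2.5\%$. The confinement in [4] is much tighter, for data very close to the exact resonance.

Several ideas are borrowed. Averaging along a periodic flow, combined with convexity, is due to Lochak [17], and the use of a resonance as a barrier to Bounemoura and Marco [5]. Adiabatic invariants were defined as actions of loops by Kruskal [16]; see [9] for a complex-analytic construction. Our loops solve an equation of Floer's type [11]. Integrating each Fourier mode from the appropriate end of a complex time domain is standard in the splitting of separatrices [12]. Other ways of avoiding the losses of normal forms are continuous averaging [21] and discrete averaging [13].

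Section 2 fixes notations. Section 3 reduces the problem and proves the stability theorems, and Section 4 checks their numerical hypotheses. The estimates on the perturbation are proved in two appendices.

## 2 Notations

For complex vectors, $x\cdot y=\sum x_iy_i$ and $|x|$ is the Hermitian norm. Operator norms are also written $|\cdot|$. Let $\mathcal J$ be the standard complex structure of $\mathbb R^8$. The Hamiltonian vector field of $h$ is $\mathcal J\nabla h$. For $\Theta\in\mathbb C$, the map $\mathcal R_\Theta=\exp(\Theta\mathcal J)$ preserves the dot product and has norm $e^{|\mathrm{Im}\,\Theta|}$.

For a function $Y$ of $\theta\in\mathbb T=\mathbb R/2\pi\mathbb Z$, we write $\langle Y\rangle$ for its mean, $\tilde Y=Y-\langle Y\rangle$ and $\|Y\|=\langle|Y|^2\rangle^{1/2}$. The projections on positive and negative Fourier modes are $\Pi_\pm$.

**Definition.** Given $A>0$, put $I(\zeta)=\frac12\zeta\cdot\zeta-A$. For positive $I_*$ and $I_b$, set
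$$\mathcal D(R',R'')=\{\zeta\in\mathbb C^8:\ |\mathrm{Re}\,\zeta|\le R',\ |\mathrm{Im}\,\zeta|\le R'',\ |I(\zeta)|\le I_*\},$$
$$S=\{y\in\mathbb R^8:\ -I_b\le I(y)\le0\},\qquad R=(R'^2+R''^2)^{1/2}.$$

## 3 The spatial, planetary three-body problem

### 3.1 Hamiltonian framework

Let $m_0,m_1,m_2$ be the masses of the Sun and of the inner and outer planets. Let $x_1,x_2$ be the Jacobi vectors, with lengths $r_1,r_2$ and reduced masses $\mu_1,\mu_2$. We use the osculating Jacobi elements $a_j,e_j,\iota_j,\lambda_j,\varpi_j,\Omega_j$, the mean motions $n_j$, and the actions
$$\Lambda_j=\mu_jn_ja_j^2,\qquad \Gamma_j=\Lambda_j\Big(1-\sqrt{1-e_j^2}\Big),\qquad \Psi_j=(\Lambda_j-\Gamma_j)(1-\cos\iota_j).$$
The vertical axis carries the total angular momentum, of length $C$. The angular momentum deficit is
$$\mathrm{AMD}=\Lambda_1+\Lambda_2-C=\textstyle\sum_j(\Gamma_j+\Psi_j).$$
We consider two sets of masses and initial data, in which all angles are arbitrary.

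**Table 1.** The hypotheses.

| | case N | case S |
|---|---|---|
| upper bound $\varepsilon_0$ for $m_1/m_0$ | $9.55\cdot10^{-4}$ | $3\cdot10^{-7}$ |
| $m_1/m_2$ | $[18.5,\,18.6]$ | $[3.33,\,3.35]$ |
| initial $n_1/n_2$ | $[13.88,\,13.90]$ | $[2.482,\,2.49]$ |
| upper bound for the initial $\mathrm{AMD}/\Lambda_2$ | $0.0096$ | $0.0049$ |
| nearby resonance $P=p/q$ | $14/1$ | $5/2$ |

There is one pair of Keplerian semi-major axes with $n_1/n_2=P$ whose energy is the energy $E$ of the system. Choose units in which this pair has $a_2=n_2=\Lambda_2=1$, and call $\alpha$ and $L$ its values of $a_1$ and $\Lambda_1$. Then $\alpha\le P^{-2/3}$ and $L=\alpha^2P\mu_1/\mu_2$. Writing $\Lambda_1=L(1+\delta_1)$ and $\Lambda_2=1+\delta_2$, the Hamiltonian is
$$H=-\frac{LP}{2(1+\delta_1)^2}-\frac1{2(1+\delta_2)^2}-\varepsilon V,\qquad V=\sum_{l\ge2}\mathsf c_l\,\frac{r_1^l}{r_2^{l+1}}\,\mathcal P_l\Big(\frac{x_1\cdot x_2}{r_1r_2}\Big).\tag1$$
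Here $\varepsilon=m_0m_1/(m_0+m_1)^2\le m_1/m_0$, the $\mathcal P_l$ are the Legendre polynomials, and $0<\mathsf c_l\le1$ are constants. Applying $(1+t)^{-1/2}\ge1-t/2$ to the two Newtonian terms of $V$ gives, at real points,
$$V\ge-r_1^2/(2r_2^3).\tag2$$

Put $\psi=\lambda_1-\lambda_2$. The Liouville form becomes
$$\Lambda_1d\psi+C\,d\lambda_2+\textstyle\sum_j\big[\Gamma_j\,d(\lambda_2-\varpi_j)+\Psi_j\,d(\lambda_2-\Omega_j)\big],$$
and $\lambda_2$ is cyclic. Let $\zeta_j^e,\zeta_j^i\in\mathbb R^2$ be the Cartesian coordinates associated with the pairs $(\Gamma_j,\lambda_2-\varpi_j)$ and $(\Psi_j,\lambda_2-\Omega_j)$. These four blocks form $\zeta\in\mathbb R^8$, and $|\zeta|^2/2=\mathrm{AMD}$. With $A=1+L-C$ we have $I(\zeta)=L\delta_1+\delta_2$.

We take $\theta=\psi/(p-q)$ as time. On the level $H=E$, the motion of $\zeta$ has Hamiltonian $-(p-q)\Lambda_1(\zeta,\psi)$; see [2, §45]. Let $\hat\Lambda_1(I)$ be the value of $\Lambda_1$ when $\varepsilon=0$, and put $\xi=\Lambda_1-\hat\Lambda_1$. Then
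$$\xi=\varepsilon gV/(P-1),$$
where $(P-1)/g$ is the mean of $n_1-n_2$ between $\hat\Lambda_1$ and $\Lambda_1$ at fixed $I$. After the substitution $\zeta\mapsto\mathcal R_{q\theta}\zeta$, the Hamiltonian is $2\pi$-periodic in $\theta$:
$$h(\zeta,\theta)=Q(I(\zeta))-f(\zeta,\theta),\qquad Q=-(p-q)(\hat\Lambda_1-L)-qI,\qquad f=q\varepsilon\,gV.\tag3$$
In (3), $gV$ is evaluated at $(\mathcal R_{q\theta}\zeta,(p-q)\theta)$. No term has been neglected.

### 3.2 Analyticity widths, convexity and initial estimates

We have $Q(0)=Q'(0)=0$. With $\nu=n_1/n_2=P(1+\delta_2)^3/(1+\delta_1)^3$, evaluated at $\xi=0$,
$$\frac{d\hat\Lambda_1}{dI}=-\frac1{\nu-1},\qquad Q''=-\frac{3(p-q)\nu}{(\nu-1)^3}\Big[\frac{\nu}{1+\delta_2}+\frac1{L(1+\delta_1)}\Big].\tag4$$
Integrating the first equation on the complex disc $|I|\le I_*$ gives the lower bound for $|\nu-1|$ in Table 2. The second equation then gives $|Q''|\le K$ and $|Q'''|\le K_3$ on this disc, and $Q''\le-K_-$ on $[-I_*,0]$. The constants $k_j$ are explained in Appendix A.

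**Table 2.** The Keplerian constants.

| | $L$ | $\alpha\le$ | $I_*$ | $\lvert\nu-1\rvert\ge$ | $K$ | $K_-$ | $K_3$ | $k_0$ | $k_1$ | $k_2$ |
|---|---|---|---|---|---|---|---|---|---|---|
| N | $[7.66,7.72]$ | 0.172154 | 0.0065 | 12.69 | 3.64 | 3.51 | 20 | 1.017 | 2.8 | 3 |
| S | $[2.453,2.469]$ | 0.542884 | 0.0013 | 1.48 | 20 | 19.3 | 410 | 1.008 | 6.6 | 7.5 |

**Lemma 1 (Size of the perturbation).** *For real $\theta$, the function $f$ is holomorphic in $\zeta$ near each of the following domains $\mathcal D(R',R'')$, and it satisfies the bounds shown.*

| domain | $R'$ | $R''$ | $\lvert f\rvert/q\varepsilon$ | $\lvert\nabla f\rvert/q\varepsilon$ | $\lvert\nabla^2f\rvert/q\varepsilon$ |
|---|---|---|---|---|---|
| N, main | 0.19 | 0.065 | 0.1328 | 1.674 | 32.1 |
| N, real | 0.165 | 0 | 0.0711 | 0.763 | |
| N, wide | 0.242 | 0.171 | 0.7253 | 17.62 | |
| S, main | 0.118 | 0.034 | 2.012 | 42.3 | 1423 |
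| S, real | 0.111 | 0 | 1.230 | | |

The proof is in Appendix A.

### 3.3 Stability in the neighbourhood of a periodic torus

**Theorem 1 (Stability of the three-body system).** *Let the masses and the initial data satisfy one column of Table 1. Put $u=\sqrt{\varepsilon_0m_0/m_1}\ge1$, and let $T_2$ be the initial period of the outer planet. Suppose that*
$$|t|\le8\cdot10^7\,e^{24(u-1)}\,T_2\quad\text{(case N)},\qquad |t|\le5\cdot10^8\,e^{22(u-1)}\,T_2\quad\text{(case S)}.$$
*Then no collision occurs up to time $t$, each semi-major axis stays within $2.5\%$ of its initial value, and $e_1<0.08$, $e_2<0.17$.*

If $\iota$ is the mutual inclination, then $\mathrm{AMD}\le\Gamma_1+\Lambda_2(1-\sqrt{1-e_2^2}\cos\iota)$. For Jupiter and Neptune, $m_0/m_1=1047.35$ and $m_1/m_2=18.535$. Their mean elements have $n_1/n_2=13.892$, $e_1<0.049$, $e_2<0.012$ and $\iota<0.017$, so $\mathrm{AMD}/\Lambda_2<0.0095$. These data are interior to case N, and $T_2=164.8$ years.

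For Jupiter and Saturn, $m_1/m_2=3.34$, $n_1/n_2=2.483$, $e_2<0.057$ and $\iota<0.022$. Apart from the value of $m_1/m_0$, these data are interior to case S, and $T_2=29.46$ years.

The proof has two parts. First we show that $I$ cannot cross a thin shell next to the resonance. Then we use the classical integrals to bound the orbital elements.

#### 3.3.1 Confinement of the action

This paragraph applies to any Hamiltonian $h=Q(I)-f$ that is real-analytic near $\mathcal D\times\mathbb T$, where $\mathcal D=\mathcal D(R',R'')$. We assume that $\sqrt{2A}\le\rho$ and $Q(0)=Q'(0)=0$, and that $Q$ satisfies the bounds $K,K_-,K_3$ of Section 3.2. Write $\bar f=\langle f\rangle$. The assumptions on $f$ are the following.

**(H1)** On $\mathcal D$, $|\nabla f|\le\eta$ and $|\nabla^2f|\le\eta'$. At the real points of $\mathcal D$ with $|\zeta|\le\rho+r_\infty$, we have $|\nabla f|\le\eta_0$. The number $r_\infty$ is chosen below.

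**(H2)** If $\zeta=\mathcal R_\Theta(y+w)\in\mathcal D$ with $y\in S$, $|\Theta|\le\Theta_0$ and $|w|\le\chi$, then
$$|\mathcal R_{-\Theta}\nabla\bar f(\zeta)|\le\eta_1,\qquad|\mathcal J\zeta\cdot\nabla\bar f(\zeta)|\le\eta_2.$$

**(H3)** The oscillation of $\bar f$ on $S$ is at most $\Delta$.

Choose $\sigma$, $\kappa$ and positive numbers satisfying
$$\gamma\ge K(R^2+I_*),\qquad\gamma'\ge3KR+K_3R^3,\qquad r\ge\sqrt2(\eta+\gamma r),\qquad r_\infty\ge\pi r/\sqrt2,$$
$$\beta>\eta'+\gamma'r_\infty,\qquad\eta_3\ge\eta'r+\gamma'r^2/2,\qquad\eta_4\ge\eta_2+R\eta_3,$$
$$v\ge KI_b\rho+\eta_1+\eta_3+4re^{-\kappa\sigma},\qquad\hat r\ge(\eta_0+0.29v)/(1-\gamma).$$
Put $\beta_1=\gamma+\beta$, $d=e^{\Theta_0}\chi+r_\infty$, $\hat r_\infty=\pi\hat r/\sqrt3$ and $I_1=(\rho+\hat r_\infty)\hat r_\infty$.

**Theorem 2 (The resonance is a barrier).** *Assume (H1)–(H3) and*
$$K(I_b\sigma+\eta_4\sigma^2/2)<\Theta_0,\qquad\sigma(\eta_1+e^{\Theta_0}\eta_3)<\chi,\tag{C1}$$
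$$\begin{gathered}\rho\cosh\Theta_0+d<R',\qquad\rho\sinh\Theta_0+d<R'',\\ I_b+\eta_4\sigma+Rr_\infty+\tfrac12\big(\rho(e^{\Theta_0}-1)+d\big)^2<I_*,\end{gathered}\tag{C2}$$
$$\begin{gathered}\sigma\ge20,\quad\tfrac23\le\kappa\le\tfrac34,\quad\beta_1\le\tfrac13,\quad\tfrac15\beta_1+\beta\le\tfrac1{10},\quad\beta\le2\gamma,\quad\rho\ge5\hat r_\infty,\\(1-\beta_1-\kappa)(\kappa-\beta_1)\ge6.76\,\beta^2.\end{gathered}\tag{C3}$$
*Let $x(\theta)$ be a continuous curve in $\mathbb R^8$ which solves Hamilton's equations whenever it lies in $\mathcal D$. If $I(x(\theta_0))\le-I_b-I_1$, then $I(x(\theta))\le I_1$ for*
$$|\theta-\theta_0|\le T:=\frac{\frac12K_-I_b^2-\Delta-\hat r^2}{9vr}\;e^{\kappa\sigma}.$$

Write $X=\mathcal J\nabla h$ and $X_Q=Q'(I)\mathcal J\zeta$. On $\mathcal D$ we have $|DX_Q|\le\gamma$ and $|D^2X_Q|\le\gamma'$. A loop of orbits, followed for an imaginary time $is$, satisfies
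$$\partial_sY=i\big(X(Y,\theta)-\partial_\theta Y\big),\qquad(\theta,s)\in\mathbb T\times[-\sigma,\sigma].\tag5$$
Our solutions of (5) are continuous on the closed cylinder. They are smooth inside it, because (5) is a Cauchy–Riemann equation.

**Lemma 2 (Existence of loops).** *For each $y\in S$ there is a solution $Y$ of (5), real at $s=0$, with*
$$\langle Y(\cdot,0)\rangle=y,\qquad\Pi_+Y(\cdot,\sigma)=0,\qquad\Pi_-Y(\cdot,-\sigma)=0.$$
*For every $s$ it satisfies $\|\tilde Y\|\le r$, $|\tilde Y|\le r_\infty$ and $\|X(Y,\cdot)-X_Q(\langle Y\rangle)\|\le r/\sqrt2$. At $s=0$ it satisfies $|\langle X(Y,\cdot)\rangle|\le KI_b\rho+\eta_1+\eta_3$.*

*Proof.* Let $\mathcal K$ be the set of continuous functions $\tilde Y$ on the cylinder with zero mean in $\theta$ and
$$\|\tilde Y(\cdot,s)\|\le r,\qquad|\tilde Y|\le r_\infty,\qquad\overline{\tilde Y(\theta,s)}=\tilde Y(\theta,-s).$$
This set is closed and convex. Given $\tilde Y\in\mathcal K$, solve $\partial_sY_0=i\langle X(Y_0+\tilde Y,\cdot)\rangle$ with $Y_0(0)=y$. By Taylor's formula,
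$$\partial_sY_0=i\big(X_Q(Y_0)-\mathcal J\nabla\bar f(Y_0)+\mathcal E\big),\qquad|\mathcal E|\le\eta_3.$$
Write $Y_0=\mathcal R_\Theta(y+w)$, where $\partial_s\Theta=iQ'(I(Y_0))$ and $\Theta(0)=0$. As long as $|\Theta|\le\Theta_0$, $|w|\le\chi$ and $|I(Y_0)|\le I_*-Rr_\infty$, hypothesis (H2) gives
$$|\partial_sI(Y_0)|\le\eta_4,\qquad|\partial_s\Theta|\le K(I_b+\eta_4|s|),\qquad|\partial_sw|\le\eta_1+e^{\Theta_0}\eta_3.$$
By (C1) and (C2) these bounds persist for $|s|\le\sigma$. For $0\le t\le1$, the point $\zeta=Y_0+t\tilde Y$ therefore satisfies
$$\begin{gathered}|\mathrm{Re}\,\zeta|\le\rho\cosh\Theta_0+d,\qquad|\mathrm{Im}\,\zeta|\le\rho\sinh\Theta_0+d,\\|I(\zeta)|\le I_b+\eta_4\sigma+Rr_\infty,\qquad|\zeta-y|\le\rho(e^{\Theta_0}-1)+d.\end{gathered}\tag6$$

The function $G=X(Y_0+\tilde Y,\cdot)-X_Q(Y_0)$ has $\|G\|\le\eta+\gamma r\le r/\sqrt2$. Define a new function by its Fourier coefficients:
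$$Y_k(s)=-i\int_s^\sigma e^{k(s-s')}G_k(s')\,ds'\quad(k>0),\qquad Y_k(s)=i\int_{-\sigma}^se^{k(s-s')}G_k(s')\,ds'\quad(k<0).$$
Its positive and negative parts each have $L^2$ norm at most $r/\sqrt2$. By Cauchy–Schwarz, $\sum_{k\ge1}e^{-ks}|G_k|\le(e^{2s}-1)^{-1/2}\|G\|$. Moreover, by the substitution $t=e^{-s}$ and Chebyshev's integral inequality,
$$\int_0^\infty\frac{e^{cs}\,ds}{\sqrt{e^{2s}-1}}\le\frac{\pi}{2(1-c)}\qquad(0\le c<1).\tag7$$
So the new function is bounded by $\pi r/\sqrt2$, and it belongs to $\mathcal K$. The resulting map $\mathcal K\to\mathcal K$ is continuous. It is compact, since its last step is convolution with an integrable kernel. Schauder's theorem gives a fixed point, and $Y=Y_0+\tilde Y$ is the required solution. ∎

We call these solutions *loops*. Since
$$I(t\zeta+(1-t)\zeta')=tI(\zeta)+(1-t)I(\zeta')-\tfrac12t(1-t)(\zeta-\zeta')\cdot(\zeta-\zeta'),$$
condition (C2) shows that the segment between any two points satisfying (6) lies in the interior of $\mathcal D$. This remains true if $y$ and the points are moved slightly.

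**Lemma 3 (Comparison).** *Let $Y$ and $Y'$ be solutions of (5), each uniformly close to a loop, and let the means $y,y'$ of these loops be close. Put $Z=Y-Y'$. Suppose that $\|\Pi_+Z(\cdot,\sigma)\|$ and $\|\Pi_-Z(\cdot,-\sigma)\|$ are at most $De^{\kappa\sigma}$. Then, at $s=0$,*
$$\|\tilde Z\|^2\le\tfrac1{12}|\langle Z\rangle|^2+\tfrac{25}{12}D^2,\qquad\sup|\tilde Z|\le\tfrac12|\langle Z\rangle|+5.3D.\tag8$$
*If $Z(\cdot,0)$ vanishes at some point, then $\|Z(\cdot,0)\|\le11.2D$ and $\sup|Z(\cdot,0)|\le22D$.*

*Proof.* By the remark on segments,
$$\partial_sZ=-i\partial_\theta Z+i\big(\mathsf A(s)+\mathsf B(\theta,s)\big)Z.$$
Here $\mathsf A$ is the average of $DX_Q$ on the segment joining the two means. Thus $|\mathsf A|\le\gamma$ and $|\mathsf B|\le\beta$. Put $\mathsf p(s)=\|\Pi_+Z\|$ and $\mathsf n(s)=\|Z-\Pi_+Z\|$. Since $\mathsf A$ commutes with $\Pi_+$,
$$\tfrac12\partial_s\mathsf p^2\ge(1-\beta_1)\mathsf p^2-\beta\mathsf{pn},\qquad\tfrac12\partial_s\mathsf n^2\le\beta_1\mathsf n^2+\beta\mathsf{pn}.$$
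Hence $N=\mathsf p^2-\mathsf n^2/25$ satisfies
$$\tfrac12\partial_sN-\kappa N\ge(1-\beta_1-\kappa)\mathsf p^2+\tfrac1{25}(\kappa-\beta_1)\mathsf n^2-\tfrac{26}{25}\beta\mathsf{pn}\ge0$$
by (C3). So $e^{-2\kappa s}N$ is nondecreasing, and
$$\mathsf p(s)^2\le\mathsf n(s)^2/25+D^2e^{2\kappa s}.$$
The symmetric inequality holds for $\Pi_-$. Adding the two at $s=0$ gives the first estimate in (8). In particular $\mathsf n(0)\le\|Z(\cdot,0)\|\le1.041|\langle Z\rangle|+1.444D$.

Condition (C3) implies $\beta\le1/12$ and $\beta_1+\beta/5\le0.34$. For $s\ge0$, Gronwall's lemma gives $\mathsf n(s)\le\mathsf n(0)e^{0.34s}+0.26De^{\kappa s}$. Therefore
$$\|\Pi_+(\mathsf A+\mathsf B)Z\|\le\beta_1\mathsf p+\beta\mathsf n\le0.1\,\mathsf n(0)e^{0.34s}+0.36De^{\kappa s}.$$
Integrate each positive mode from $\sigma$ to $0$ and use (7). The boundary term is at most $0.007D$, because $\sigma\ge20$. We obtain
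$$|\Pi_+Z(\theta,0)|\le0.238\,\|Z(\cdot,0)\|+2.27D.$$
The same bound holds for $\Pi_-$, which proves the second estimate in (8). If $Z(\cdot,0)$ vanishes somewhere, this estimate gives $|\langle Z\rangle|\le10.6D$, and the last assertion follows. ∎

Taking $D=0$ shows that the restriction of a loop to $s=0$ is determined by $y$. We denote it by $Y_y$. For each $\theta$, the map $y\mapsto\tilde Y_y(\theta)$ is locally $\frac12$-Lipschitz.

We next move a loop in real time. Let $\phi_\theta^\tau$ be the flow of $X$ from time $\theta$ to time $\theta+\tau$. For small real $\tau$ put
$$Y^\tau(\theta+\tau,s)=\phi_\theta^\tau(Y(\theta,s)).$$
The flow is holomorphic in the initial point, and $\partial_\theta\phi_\theta^\tau=X(\phi_\theta^\tau,\theta+\tau)-D\phi_\theta^\tau\,X(\cdot,\theta)$. Hence $Y^\tau$ also solves (5). By Lemma 2,
$$\|\Pi_\pm Y^\tau(\cdot,\pm\sigma)\|\le|\tau|\,r/\sqrt2+O(\tau^2).\tag9$$
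At $s=0$, define
$$U(Y)=X(Y,\cdot)-\partial_\theta Y,\qquad W(Y)=\big\langle h(Y,\cdot)-\tfrac12\partial_\theta Y\cdot\mathcal JY\big\rangle.$$
Then $\partial_\tau Y^\tau=U(Y^\tau)$ and $dW(Y)Z=\langle U(Y)\cdot\mathcal JZ\rangle$. Consequently $W(Y^\tau)$ does not depend on $\tau$.

**Lemma 4 (The action of a loop).** *For $y\in S$,*
$$\|U(Y_y)\|\le1.042\,v,\qquad|\tilde Y_y|\le\hat r_\infty,\qquad|W(Y_y)-Q(I(y))+\bar f(y)|\le\hat r^2/2.$$

*Proof.* Lemma 2 gives $|\langle U\rangle|\le v-4re^{-\kappa\sigma}$. Apply (8) and (9) to $Y^\tau-Y$, divide by $\tau$ and let $\tau\to0$. This gives $\|\tilde U\|\le0.29v$, and the first bound follows.

Since $Y=Y_y$ is real and $\partial_\theta Y=\tilde X-\tilde U$,
$$\|\tilde Y\|\le\|\partial_\theta Y\|\le\eta_0+\gamma\|\tilde Y\|+0.29v.$$
Thus both norms are at most $\hat r$. The second bound follows from $\sum_{k\ne0}k^{-2}=\pi^2/3$.

Substituting $\partial_\theta Y=X-U$ in $W$ gives
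$$W-\langle h(y,\cdot)\rangle=\big\langle h(Y,\cdot)-h(y,\cdot)-\tfrac12\nabla h(Y,\cdot)\cdot\tilde Y\big\rangle+\tfrac12\langle\tilde U\cdot\mathcal J\tilde Y\rangle.$$
In the first mean, $Q$ contributes at most $\gamma'r_\infty\hat r^2/12$, by the trapezoid rule and $\langle\tilde Y\rangle=0$. The function $f$ contributes at most $\eta_0\hat r/2+\eta'\hat r^2/4$. The total is at most $\frac12(1-\gamma)\hat r^2+\frac14\beta\hat r^2\le\hat r^2/2$. ∎

*Proof of Theorem 2.* Since $I\ge-A$ on $\mathbb R^8$, we have $A-I_b\ge I_1$. So the inner radius $\rho_-$ of $S$ exceeds $3\hat r_\infty$. Let $\mathrm{pr}$ be the radial retraction onto $S$. Extend $\tilde Y_y(\theta)$ to all $y\in\mathbb R^8$ by
$$\Phi(y,\theta)=\min(1,|y|/\rho_-)\,\tilde Y_{\mathrm{pr}(y)}(\theta).$$
This map is continuous, bounded by $\hat r_\infty$, and Lipschitz in $y$ with constant $\frac12+\frac13<1$. There is therefore a unique continuous curve $y(\theta)$ with
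$$x(\theta)=y(\theta)+\Phi(y(\theta),\theta).$$
We have $I(y(\theta_0))\le-I_b$. As long as $I(y(\theta))\le0$, we have $I(x(\theta))\le I_1$.

Suppose that $I(y(\theta))$ reaches $0$. Then there is a time interval on which $y$ stays in $S$ and passes from $I=-I_b$ to $I=0$. By (H3) and Lemma 4, the quantity $W(Y_{y(\theta)})$ changes on this interval by at least $\frac12K_-I_b^2-\Delta-\hat r^2$.

It remains to bound its rate of change. Let $\theta$ and $\theta+\tau$ lie in the interval, and let $Y$ and $Y'$ be the loops of $y(\theta)$ and $y(\theta+\tau)$. Both $Y^\tau$ and $Y'$ take the value $x(\theta+\tau)$ at the point $(\theta+\tau,0)$. By (9) and Lemma 3, their difference $Z=Y'-Y^\tau$ at $s=0$ satisfies
$$\|Z\|\le11.2\,|\tau|\,re^{-\kappa\sigma}/\sqrt2+O(\tau^2),\qquad\sup|Z|=O(\tau).$$
The second term of $W$ is quadratic, so
$$W(Y')-W(Y)=W(Y')-W(Y^\tau)=\tfrac12\big\langle(U(Y')+U(Y^\tau))\cdot\mathcal JZ\big\rangle+O(\tau^2).$$
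By Lemma 4, $W(Y_{y(\theta)})$ is Lipschitz in $\theta$ with constant $9vre^{-\kappa\sigma}$. The interval therefore has length at least $T$. ∎

#### 3.3.2 Proof of the main stability theorem

Section 4 shows that Theorem 2 applies to (3) with the following values.

| | $\rho$ | $I_b+I_1\le$ | $T\ge$ |
|---|---|---|---|
| N | 0.157 | $2.1\cdot10^{-3}$ | $5.3\cdot10^8\,e^{24(u-1)}$ |
| S | 0.111 | $4.3\cdot10^{-4}$ | $1.6\cdot10^9\,e^{22(u-1)}$ |

At $t=0$, put $\varkappa=(n_1/(Pn_2))^{1/3}$. Then $1+\delta_2=\varkappa(1+\delta_1)$, and $H=E$ reads
$$(1+\delta_1)^2=\frac{LP+\varkappa^{-2}}{LP+1-2\varepsilon V}.$$
Table 1 gives the following ranges at $t=0$, where $A=\mathrm{AMD}-I$.

| | $10^3I$ | $10^3\delta_2$ | $A\le$ |
|---|---|---|---|
| N | $[-2.65,-2.17]$ | $[-2.9,-2.3]$ | 0.01225 |
| S | $[-1.25,-0.68]$ | $[-2.1,-1.1]$ | 0.00615 |

Thus $\sqrt{2A}\le\rho$, and initially $I\le-I_b-I_1$.

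Follow the orbit as long as $I\le10^{-3}$. Conservation of angular momentum gives $I\ge-A$ and $|\zeta|^2\le2A+2\cdot10^{-3}$. We also have $e_j^2\le|\zeta|^2/\Lambda_j$. Conservation of energy and (4) then give the following bounds, by continuity.

| | $10^3\delta_1$ | $10^3\delta_2$ | $e_1\le$ | $e_2\le$ | $r_1/r_2\le$ |
|---|---|---|---|---|---|
| N | $[-0.02,0.14]$ | $[-13.4,1.1]$ | 0.059 | 0.165 | 0.225 |
| S | $[-0.3,1.8]$ | $[-10.6,1.7]$ | 0.077 | 0.121 | 0.69 |

These bounds imply all the conclusions of Theorem 1. They also give $\varepsilon|V|<10^{-4}$ and $\varepsilon|\partial V/\partial\Lambda_1|<10^{-3}$, so that
$$0<d\psi/dt\le1.01(P-1).$$
Hence $\theta$ is a legitimate time, and $d\theta/dt\le1.01/q$. By Theorem 2, $I\le I_1<10^{-3}$ for $|t|\le qT/1.01$. Since $T_2<2\pi$, this time is at least $qT/(2.02\pi)$ initial periods of the outer planet. That is the bound in Theorem 1. ∎

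## 4 Examples and concrete computations

We first treat $u=1$. Take the main domain of Lemma 1 as $\mathcal D$, with the following constants.

| | N | S | | N | S |
|---|---|---|---|---|---|
| $I_b$ | $1.7\cdot10^{-3}$ | $3.45\cdot10^{-4}$ | $\Delta$ | $2.44\cdot10^{-6}$ | $8.8\cdot10^{-7}$ |
| $\sigma$ | 32 | 34 | $\gamma$ | 0.171 | 0.328 |
| $\kappa$ | 3/4 | 2/3 | $\gamma'$ | 2.36 | 8.13 |
| $\Theta_0$ | 0.25 | 0.28 | $r$ | $3\cdot10^{-3}$ | $6.9\cdot10^{-5}$ |
| $\chi$ | 0.014 | 0.0013 | $r_\infty$ | $6.67\cdot10^{-3}$ | $1.54\cdot10^{-4}$ |
| $\eta$ | $1.6\cdot10^{-3}$ | $2.6\cdot10^{-5}$ | $\beta$ | 0.047 | 0.0022 |
| $\eta'$ | 0.031 | $8.7\cdot10^{-4}$ | $\eta_3$ | $1.04\cdot10^{-4}$ | $8\cdot10^{-8}$ |
| $\eta_0$ | $7.3\cdot10^{-4}$ | $2.6\cdot10^{-5}$ | $\eta_4$ | $2.6\cdot10^{-5}$ | $3.3\cdot10^{-6}$ |
| $\eta_1$ | $3\cdot10^{-4}$ | $3.5\cdot10^{-5}$ | $v$ | $1.38\cdot10^{-3}$ | $8.02\cdot10^{-4}$ |
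| $\eta_2$ | $5.1\cdot10^{-6}$ | $3.2\cdot10^{-6}$ | $\hat r$ | $1.37\cdot10^{-3}$ | $3.85\cdot10^{-4}$ |

In both cases (H1) follows from Lemma 1.

### 4.1 The 14:1 resonance: Jupiter and Neptune

Here (H2) and (H3) require estimates on the averaged perturbation, which are proved in Appendix B.

**Lemma 5.** *In case N, with the above $I_b,\Theta_0,\chi$, hypotheses (H2) and (H3) hold with*
$$\eta_1=0.314\,\varepsilon,\qquad\eta_2=0.00531\,\varepsilon,\qquad\Delta=0.00255\,\varepsilon.$$

The five inequalities in (C1) and (C2) read
$$0.2465<0.25,\quad0.01388<0.014,\quad0.1866<0.19,\quad0.0644<0.065,\quad0.00628<0.0065.$$
In (C3) we have $\beta_1=0.218$, and the last inequality reads $0.0170\ge0.0150$. Finally, $I_1<4\cdot10^{-4}$ and
$$T\ge\frac{5.071\cdot10^{-6}-2.44\cdot10^{-6}-1.877\cdot10^{-6}}{3.726\cdot10^{-5}}\;e^{24}>5.3\cdot10^8.$$

### 4.2 The 5:2 resonance: Jupiter and Saturn

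For (H2) it suffices to take $\eta_1\ge e^{\Theta_0}\eta$ and $\eta_2\ge R\eta$. On the real domain of Lemma 1 we have $gV\le1.230$. By (2) and the last column of Table 3 in Appendix A,
$$gV\ge-\frac{k_0\bar\alpha^2}{2(1-\bar e)}\ge-0.227.$$
This gives (H3). The inequalities in (C1) and (C2) read
$$0.2728<0.28,\quad0.0012<0.0013,\quad0.1173<0.118,\quad0.0334<0.034,\quad0.00119<0.0013.$$
In (C3) we have $\beta_1=0.3302$, and the last inequality reads $0.00105\ge0.00004$. Finally, $I_1<8\cdot10^{-5}$ and
$$T\ge\frac{1.1485\cdot10^{-6}-8.8\cdot10^{-7}-1.483\cdot10^{-7}}{4.981\cdot10^{-7}}\;e^{68/3}>1.6\cdot10^9.$$

### 4.3 Smaller masses

For $u>1$, rescale the constants as follows:

- divide $\eta,\eta',\eta_0,\dots,\eta_4,\Delta,r,r_\infty$ by $u^2$;
- divide $I_b,v,\hat r$ by $u$;
- multiply $\sigma$ by $u$.

All the hypotheses remain true. The value of $T$ is multiplied by $u\,e^{\kappa\sigma(u-1)}$, where $\kappa\sigma$ equals $24$ in case N and $68/3$ in case S. This gives the values used in Section 3.3.2.

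## Appendix A. Proof of Lemma 1

The domains are invariant under real rotations. We may therefore estimate $gV$ with $\lambda_2=0$ and $\lambda_1$ real. Dots denote derivatives along a complex line $\zeta+\tau\zeta_*$ with $|\zeta_*|=1$. Second derivatives are needed only on the two main domains. The norm of a complex symmetric bilinear form is attained on the diagonal, so these derivatives control $\nabla^2f$.

**The actions.** For the moment, let $\xi$ be any function with
$$|\xi|\le10^{-4},\qquad|\dot\xi|\le R/100,\qquad|\ddot\xi|\le10^{-2}.\tag{10}$$
Let $1/\vartheta$ be the lower bound for $|\nu-1|$ in Table 2. Since $|\dot I|\le R$ and $|\ddot I|\le1$, equation (4) gives
$$L|\delta_1|\le\vartheta I_*+10^{-4},\qquad L|\dot\delta_1|\le(\vartheta+0.01)R,\qquad L|\ddot\delta_1|\le\vartheta+\frac{KR^2}{p-q}+0.01.$$
The bounds for $\delta_2=I-L\delta_1$ are these, increased by $I_*$, $R$ and $1$ respectively.

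The $l$-th term of $gV$ contains the factor $A_l=g(1+\delta_1)^{2l}(1+\delta_2)^{-2l-2}$. Use $n_1-n_2=P(1+\delta_1)^{-3}-(1+\delta_2)^{-3}$, together with $2l+2\le2.4(l+\frac12)$ and $1\le0.4(l+\frac12)$. With the constants of Table 2 we obtain
$$|A_l|\le k_0^{l+1},\qquad|(\log A_l)\dot{}\,|\le k_1R\,(l+\tfrac12),\qquad|(\log A_l)\ddot{}\,|\le k_2\,(l+\tfrac12).$$

**The normalized elements.** For planet $j$, put
$$\mathbf d=\frac{\zeta_j^e}{\sqrt{\Lambda_j}},\qquad c=\sqrt{1-\tfrac14\mathbf d\cdot\mathbf d},\qquad\mathbf e=c\,\mathbf d,\qquad\mathbf v=\frac{\zeta_j^i}{\sqrt{\Lambda_j(1-\frac12\mathbf d\cdot\mathbf d)}}.$$
Up to a reflection, $\mathbf e$ is the eccentricity vector and $\mathbf v=2\sin(\iota_j/2)(\cos\Omega_j,\sin\Omega_j)$.

Each of $\mathbf d,\mathbf e,\mathbf v$ is a block of $\zeta$, divided by $\sqrt L$ if $j=1$, times a scalar. This scalar differs from $1$ by at most $\mu=0.004+0.27R^2$. The first two derivatives of its logarithm are at most $1.4R$ and $1.5$. Put
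$$\hat R'=R'+\mu R,\qquad\hat R''=R''+\mu R,\qquad t_1=(1+\mu)(1+1.4R^2),\qquad G_L=\sqrt{1+1/L}.$$
For each of the four blocks we thus have common bounds for the real part, the imaginary part, and the first two derivatives of its vectors. After the bounds for planet 1 are multiplied by $\sqrt L$, these four quadruples have Euclidean norms at most
$$\hat R',\qquad\hat R'',\qquad t_1,\qquad0.9.\tag{11}$$

**Kepler's problem.** The eccentric longitude $F$ solves $F=\lambda+\mathbf e\cdot(\sin F,-\cos F)$. Put $\mathbf n(F)=(\cos F,\sin F)$ and $b_\pm=\frac12(\mathbf d_1\pm i\mathbf d_2)e^{\mp iF}$. In the orbital plane, the coordinates $z_\pm=(x^{(1)}\pm ix^{(2)})/a$ and the distance are
$$z_\pm=e^{\pm iF}(c-b_\pm)^2,\qquad r/a=1-\mathbf e\cdot\mathbf n(F).$$
Choose $\bar x$ with $\hat R''\cosh\bar x+\hat R'\sinh\bar x\le\bar x$, and put
$$\bar e=(1+\mu)R\sqrt{\cosh2\bar x},\qquad\bar b=(\hat R'+\hat R'')\Big(\frac{e^{\bar x}}2+\frac R7\Big),$$
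$$\ell'=\frac{-2\log(1-\bar b)}{\hat R'+\hat R''},\qquad\ell''=\ell'+\frac{\bar x}{\hat R''}.$$
The right side of Kepler's equation is a contraction of the strip $|\mathrm{Im}\,F|\le\bar x$, with constant $\bar e$.

Let $e',e''$ be the bounds for the real and imaginary parts of $\mathbf d$ and $\mathbf e$. Then
$$|\mathrm{Im}\,F|\le\frac{\bar x\,e''}{\hat R''},\qquad|c-1|+|b_\pm|\le\bar b\,\frac{e'+e''}{\hat R'+\hat R''}.$$
By convexity of $-\log(1-t)$, the four numbers $|z_\pm|$ and $|z_\pm|^{-1}$ are at most $N=\exp(\ell'e'+\ell''e'')$. Also $|a/r|\le1/(1-\bar e)$.

Now let $\mathbf d$ and $\mathbf e$ move linearly with speed at most $1$. Differentiating Kepler's equation shows that the first and second derivatives of $F$, and of $r/a$, are bounded by
$$F_1=\frac{\sqrt{\cosh2\bar x}}{1-\bar e},\qquad F_2=F_1^2\Big(2+\frac{\bar e}{1-\bar e}\Big).$$
The first and second derivatives of $c-b_\pm$ are bounded by
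$$B_1=\frac R{3.8}+\frac{e^{\bar x}}{\sqrt2}+\bar bF_1,\qquad B_2=0.26+\sqrt2\,e^{\bar x}F_1+\bar b(F_2+F_1^2).$$
The quadratic mean of the two first derivatives is at most $B_0=R/3.8+e^{\bar x}/2+\bar bF_1$. Put
$$c_1=\max\Big\{F_1+\frac{2B_0}{1-\bar b},\ \frac{2F_1}{1-\bar e}\Big\},$$
$$c_2=\Big(F_1+\frac{2B_1}{1-\bar b}\Big)^2+F_2+\frac{2B_2}{1-\bar b}+\frac{2B_1^2}{(1-\bar b)^2}-c_1^2.$$
The planar vectors $x/a$ and $ax/r^2$ have coordinates $(z_+,z_-)$ and $(1/z_-,1/z_+)$. Their first two derivatives have Hermitian norms at most $Nc_1$ and $N(c_1^2+c_2)$.

Relative to the bound $1/(1-\bar e)$, the first two derivatives of $a/r$ are at most $c_1/2$ and $c_1^2/4+c_2/2$. The last claim is the inequality
$$\frac{F_2}{1-\bar e}+\frac{2F_1^2}{(1-\bar e)^2}\le\frac{c_1^2}4+\frac{c_2}2,$$
which reads $9.7\le10.8$ in case N and $6.7\le7.6$ in case S.

**The multipoles.** Let $\mathcal Z_l(x,y)$ be the polynomial equal to $|x|^l|y|^l\mathcal P_l(x\cdot y/|x||y|)$ for real $x,y$. The $l$-th term of $gV$ is
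$$\mathsf c_lA_l\alpha^l\,\frac{a_2}{r_2}\,\mathcal Z_l\Big(\frac{x_1}{a_1},\frac{a_2x_2}{r_2^2}\Big).$$
We use Banach's theorem [3]: on a real Hilbert space, a symmetric multilinear form has the same norm as its restriction to the diagonal. Applied twice, it shows that the polarization of $\mathcal Z_l$ has norm $1$.

An orbital plane is rotated into space by the unit quaternion $\mathbf q=(\sqrt{1-\mathbf v\cdot\mathbf v/4},\ \mathbf v/2,\ 0)$. The rotation is a trilinear map of $(\mathbf q,\mathbf q,x)$ of norm $1$. So $\mathcal Z_l$ is a real multilinear form, of norm at most $1$, in $2l$ planar vectors and $4l$ quaternions.

For a complex vector, put
$$|x|_*=\inf\Big\{\sum|t_i||x_i|:\ x=\sum t_ix_i,\ t_i\in\mathbb C,\ x_i\text{ real}\Big\}.$$
A real multilinear form of norm $1$ is bounded by the product of the norms $|\cdot|_*$ of its arguments. Two of the arguments may be measured in the Hermitian norm instead, because a real matrix keeps its operator norm over $\mathbb C$. We use this for the differentiated arguments.

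A planar vector satisfies $|x|_*\le\max|z_\pm|$, since the bidisc is the convex hull of its torus. Since $\mathbf q\cdot\mathbf q=1$, we have $|\mathbf q|_*\le e^{|\mathrm{Im}\,\mathbf q|}$. Direct differentiation gives
$$2|\mathrm{Im}\,\mathbf q|\le\sqrt{1.03}\,|\mathrm{Im}\,\mathbf v|,\qquad2|\dot{\mathbf q}|\le\sqrt{1.03}\,|\dot{\mathbf v}|,\qquad2|\ddot{\mathbf q}|\le0.52|\dot{\mathbf v}|^2+\sqrt{1.03}\,|\ddot{\mathbf v}|.$$

Now combine the four blocks by Cauchy–Schwarz and (11). Put
$$\bar\alpha=k_0\alpha\exp\Big[G_L\big(\ell'\hat R'+\sqrt{\ell''^2+1.03}\,\hat R''\big)\Big],\qquad c_*=G_Lt_1\sqrt{c_1^2+1.03}+k_1R,$$
$$M_j=\frac{k_0}{1-\bar e}\sum_{l\ge2}(l+\tfrac12)^j\bar\alpha^l.$$
The Leibniz and chain rules give
$$|gV|\le M_0,\qquad|(gV)\dot{}\,|\le M_1c_*,$$
$$|(gV)\ddot{}\,|\le M_2c_*^2+M_1\Big(c_2t_1^2+0.9\,G_L\sqrt{c_1^2+1.03}+k_2\Big).$$
Table 3 lists the values, rounded up. They give the bounds of Lemma 1.

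**Table 3.**

| | N, main | N, real | N, wide | S, main | S, real |
|---|---|---|---|---|---|
| $\bar x$ | 0.085 | 0.0023 | 0.25 | 0.04 | 0.001 |
| $\bar e$ | 0.2053 | 0.1669 | 0.3234 | 0.1240 | 0.1119 |
| $\bar b$ | 0.1496 | 0.0886 | 0.2939 | 0.0829 | 0.0582 |
| $\ell'$ | 1.242 | 1.099 | 1.621 | 1.124 | 1.064 |
| $\ell''$ | 2.492 | 2.327 | 3.016 | 2.267 | 2.294 |
| $\bar\alpha$ | 0.2744 | 0.2139 | 0.4941 | 0.7109 | 0.6318 |
| $c_1$ | 3.190 | 2.882 | 4.915 | 2.611 | |
| $c_2$ | 16.64 | | | 11.89 | |
| $c_*$ | 4.379 | 3.873 | 6.988 | 4.232 | |
| $M_0$ | 0.1328 | 0.0711 | 0.7253 | 2.012 | 1.230 |
| $M_1$ | 0.3821 | 0.1969 | 2.522 | 9.974 | |
| $M_2$ | 1.169 | | | 66.6 | |

It remains to justify (10). The map $\xi\mapsto\varepsilon gV/(P-1)$ sends the disc $|\xi|\le10^{-4}$ into a strictly smaller disc. It therefore has a unique fixed point, holomorphic in $\zeta$ and $\varepsilon$. Whenever this fixed point satisfies (10), the bounds just proved show that it satisfies (10) strictly. It does so for $\varepsilon=0$, hence for all $\varepsilon\le\varepsilon_0$ by continuity. ∎

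## Appendix B. Proof of Lemma 5

In case N, $\bar f$ is invariant under $\mathcal R_{2\pi/13}$. So $\bar f=\sum_jf_j$ with $f_j\circ\mathcal R_\Theta=e^{13ij\Theta}f_j$. The term $f_0$ is the average of $\varepsilon gV$ over both mean longitudes. Let $z=y+w$ with $y\in S$ and $|w|\le0.014$. Then $|z|\le0.171$ and $|I(z)|\le0.004$.

**The resonant harmonics.** For $|\mathrm{Im}\,\Theta|\le0.8$, the point $\mathcal R_\Theta z$ lies in the wide domain. Shifting the contour in $\Theta$ gives
$$|f_j(z)|\le0.726\,\varepsilon e^{-10.4|j|},\qquad|\nabla f_j(z)|\le39.3\,\varepsilon e^{-10.4|j|}.$$
For $|\Theta|\le0.25$, the terms with $j\ne0$ therefore contribute to $\mathcal R_{-\Theta}\nabla\bar f(\mathcal R_\Theta z)$ at most
$$39.3\,\varepsilon\sum_{j\ge1}\big(e^{-7.15j}+e^{-13.65j}\big)<0.031\,\varepsilon.$$
Since $\mathcal Jz\cdot\nabla f_0(z)=0$, this gives $\eta_2=0.171\cdot0.031\,\varepsilon<0.00531\,\varepsilon$. The same terms contribute at most $9\cdot10^{-5}\varepsilon$ to the oscillation on $S$.

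**Removal of $\xi$.** Let $f_0^*$ be defined like $f_0$, but with $\xi=0$. Repeat the first-derivative estimate of Appendix A with $\zeta$ fixed and $\xi$ variable. On the main domain it gives $|\partial_\xi(gV)|\le4M_1$. Since $|\xi|\le\varepsilon M_0/13$, we obtain
$$|f_0-f_0^*|\le1.5\cdot10^{-5}\varepsilon.$$
The ball of radius $0.01$ about $z$ lies in the main domain. By Cauchy's inequality, $|\nabla(f_0-f_0^*)(z)|\le0.002\,\varepsilon$.

**The secular gradient.** Let $O$ be the rotation of the outer orbital plane, and let $\mathbf e$ be the outer eccentricity vector. Passing from the mean to the true longitude $\varphi$ gives
$$\Big\langle\frac{a_2}{r_2}\mathcal Z_l\Big(x,\frac{a_2x_2}{r_2^2}\Big)\Big\rangle_{\lambda_2}=(1-\mathbf e\cdot\mathbf e)^{1/2-l}\,\Big\langle(1+\mathbf e\cdot\mathbf n(\varphi))^{l-1}\,\mathcal Z_l(x,O\mathbf n(\varphi))\Big\rangle_\varphi.$$
This identity extends to complex elements. For $l=2$ the last mean equals $-\frac12\mathcal Z_2(x,O(0,0,1))$.

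We estimate it at $z$ with the constants of the main domain. There $|\mathbf e|\le0.174$. The product of $k_0\alpha$ with the bounds for $|x_1/a_1|_*$ and for the rotation $O$ is at most $0.194$. Relative to their bounds, the factors have derivatives at most:

- $lt_1\sqrt{(c_1^2+1.03)/L+1.03}\le1.70\,l$ for $\mathcal Z_l$;
- $0.193(2l-1)$ for the power of $1-\mathbf e\cdot\mathbf e$;
- $0.914(l-1)$ for the power of $1+\mathbf e\cdot\mathbf n$, which is absent when $l=2$;
- $0.563(l+\frac12)$ for $A_l$.

The term $l=2$ of $f_0^*/\varepsilon$ thus has gradient at most $0.0201\cdot5.39<0.109$. The remaining terms contribute at most
$$\sum_{l\ge3}0.854\cdot0.235^l\cdot3.57\,l<0.172.$$
Adding the contributions gives $\eta_1=(0.109+0.172+0.002+0.031)\,\varepsilon=0.314\,\varepsilon$.

**The secular oscillation.** On $S$, with $\xi=0$ and mutual inclination $\iota$, we have
$$e_1\le0.0568,\qquad e_2\le0.1572,\qquad\sin^2(\iota/2)\le0.00712,\qquad1\le A_l\le1.004^{l+1}.$$
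Use the true anomalies $\varphi_j$ as variables. The $l$-th term of $f_0^*/\varepsilon$ is $\mathsf c_lA_l\alpha^l$ times the mean of $\omega_1\omega_2\mathcal P_l(\cos\Upsilon)$, where $\Upsilon$ is the angle between the planets and
$$\omega_1=\frac{(1-e_1^2)^{l+3/2}}{(1+e_1\cos\varphi_1)^{l+2}},\qquad\omega_2=\frac{(1+e_2\cos\varphi_2)^{l-1}}{(1-e_2^2)^{l-1/2}}.$$
Only the part of $\omega_j$ with the parity of $l$ in $\cos\varphi_j$ contributes.

- For $l=2$, the mean is $(1-e_2^2)^{-3/2}(\frac14+\frac38e_1^2-\frac34\varsigma)$. Here $\varsigma$ is the mean square height of $x_1/a_1$ above the outer plane, so $0\le\varsigma\le\frac12(1+4e_1^2)\sin^2\iota$. The product of the mean with $A_2$ lies in $[0.2391,0.2640]$. The oscillation is at most $7.4\cdot10^{-4}$.
- For $l=3$, the odd parts are at most $0.2905|\cos\varphi_1|$ and $0.335|\cos\varphi_2|$. The term has modulus at most $2.05\cdot10^{-4}$, so its oscillation is at most $4.1\cdot10^{-4}$.
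- For $l=4$, the even part of $\omega_1$ is within $0.07$ of $1$. The even part of $\omega_2$ is at least $1$ and has mean at most $1.132$. Replacing both of them and $A_4$ by $1$ changes the mean by at most $0.236$. Replacing $\iota$ by $0$ then changes it by at most $20\sin^2(\iota/2)\le0.143$, and leaves a constant. The oscillation is at most $2\cdot0.379\,\alpha^4<6.7\cdot10^{-4}$.
- For $l\ge5$, comparison with the weights for $l=4$ bounds the term by $1.236\,\alpha^4\cdot0.2168^{l-4}$. The oscillation of the sum is at most $6.1\cdot10^{-4}$.

These four bounds add up to $2.43\cdot10^{-3}$. The resonant harmonics add $9\cdot10^{-5}$, and the difference $f_0-f_0^*$ adds $3\cdot10^{-5}$. Hence $\Delta=0.00255\,\varepsilon$. ∎
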